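# Kramers' turnover formula: the Eyring–Kramers law for arbitrary friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1940 Kramers obtained two formulas for the rate at which an inertial Brownian particle crosses a potential barrier, one for weak and one for stronger friction. Connecting them is known as the turnover problem. Mel'nikov and Meshkov proposed an answer in 1986, on the basis of a formal approximation. We prove their formula, for the escape from a well and for the transition between two wells. The relative error tends to zero with the temperature, uniformly over all positive values of the friction. The barrier may be flat of any finite order, in which case a second universal function replaces Kramers' square-root factor. The proof uses, for a degenerate, nonreversible diffusion, fibrewise estimates that resemble the capacity estimates of Berglund and Gentz for nonquadratic saddles.

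*Mathematics Subject Classification.* 60J60, 60J45 (primary), 82C31, 35Q84 (secondary).

## 1 Introduction

A particle of unit mass in a potential $V:\mathbb R\to\mathbb R$, with friction $\gamma>0$ and temperature $\varepsilon>0$, follows the Langevin equation
$$dq_t=p_t\,dt,\qquad dp_t=-V'(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma\varepsilon}\,dW_t. \tag{1.1}$$
Let $V$ have a well at $a<0$ and a barrier at $0$, with $V''(a)=\omega_a^2$ and $V''(0)=-\omega^2$. The mean escape time is customarily written
$$\mathbb E\tau=\frac{2\pi}{\omega_a\,\kappa}\,e^{[V(0)-V(a)]/\varepsilon}.$$
Kramers [Kr40] derived two expressions for the transmission factor $\kappa$ at low temperature. For moderate or strong friction he found
$$\kappa\simeq\sqrt{1+\frac{\gamma^2}{4\omega^2}}-\frac{\gamma}{2\omega}, \tag{1.2}$$
and for weak friction
$$\kappa\simeq\frac{\gamma I_a}{\varepsilon}, \tag{1.3}$$
where $I_a$ is the action of the orbit at the barrier energy. As $\gamma\to0$, the first expression tends to $1$ and the second to $0$. Kramers left the intermediate range open.

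This turnover problem has a large physics literature, reviewed in [HTB90, Me91]. Mel'nikov and Meshkov [MM86] replaced the energies at successive approaches to the barrier by a Gaussian random walk, and solved the resulting Wiener–Hopf equation. They concluded that (1.2) should be multiplied by $\Upsilon(\gamma I_a/\varepsilon)$, where
$$\Upsilon(t)=\exp\left\{\frac1\pi\int_0^\infty\frac{\log\big(1-e^{-t(y^2+1/4)}\big)}{y^2+1/4}\,dy\right\}. \tag{1.4}$$
Pollak, Grabert and Hänggi [PGH89] gave another formal derivation.

The rigorous results we know of keep one of the two parameters fixed. For fixed $\gamma$, the prefactor (1.2) was established for small eigenvalues by Hérau, Hitrik and Sjöstrand [HHS11] and by Bony, Le Peutrec and Michel [BLM22]. Lee, Ramil and Seo [LRS25] proved it for mean transition times, and [WZ26] treats third-order dynamics. These works allow any dimension and assume quadratic saddles. For fixed $\varepsilon$ and $\gamma\to0$, Freidlin and Weber [FW98] proved convergence to a diffusion of the energy, the mechanism behind (1.3). Neither limit reaches the range $\gamma\asymp\varepsilon$, and to our knowledge (1.4) has not been proved.

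Here we prove it, uniformly in $\gamma\in(0,\infty)$ and for barriers that need not be quadratic. We consider one degree of freedom, as Kramers did, and we give no rate of convergence.

In working with capacities and allowing flat barriers we follow Berglund and Gentz [BG10], who built on [BEGK04]. They bound a Dirichlet form along one-dimensional fibres and leave the degenerate directions of the saddle unexpanded. The capacity then becomes a transversal integral divided by a longitudinal one, and a universal function describes a whole neighbourhood of the degenerate parameter value. One can view $\gamma=0$ as such a value, at which the entire separatrix acts as the saddle. The Dirichlet form of (1.1) only controls derivatives in $p$, so our fibres are the lines $q=\text{const}$. We pass from one fibre to another by a moment identity of the kind used in hypocoercivity [DMS15]. The same fibres yield pointwise estimates that hold for all $\gamma$.

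Several other ingredients are borrowed. The Wiener–Hopf computation is that of [MM86]. The coordinates along the separatrix are those used for cellular flows [Ko04, NPR05]. Working with a resolvent follows [LMS25], and our Lyapunov function is a reweighted version of a standard one [MSH02].

Section 2 introduces the setting and the two universal functions. Section 3 states the results on capacities and first-passage times, and Section 4 describes the regimes they cover. The proofs are in Section 5, and the Wiener–Hopf problem is solved in Appendix A.

## 2 Potentials, scales and universal functions

### 2.1 The potential

We assume throughout that $V$ is smooth and has exactly three critical points $a<0<b$. We also assume that $V(q)\to\infty$ and $\liminf|V'(q)|>0$ as $|q|\to\infty$, that $V''(a)=\omega_a^2>0$, and that
$$V(q)=-\frac{\nu}{2m}\,q^{2m}+O(|q|^{2m+1})\qquad\text{as } q\to0$$
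for some $\nu>0$ and some integer $m\ge1$.

Let $H=\frac12p^2+V(q)$. The set $\{H=0\}$ is a figure eight, whose loops enclose areas $I_a$ and $I_b$. Fix $h$ with $0<h<\min\{-V(a),-V(b)\}$. The process $x_t=(q_t,p_t)$ starts in
$$A=\{q<0,\ H\le-h\}.$$
We study the first time $\tau$ at which it enters an open set $B$ of one of two kinds.

- **Transition.** $(b,0)\in B\subset\widehat B:=\{q>0,\ H<-h\}$.
- **Escape.** $B=\widehat B:=\{q>q_1\}$, where $0<q_1<b$ and $V(q_1)\ge-h$. In this case we put $I_b=\infty$ in all formulas.

The barrier has width $\ell=(\varepsilon/\nu)^{1/2m}$ at temperature $\varepsilon$. Friction enters through two parameters,
$$\Delta=\frac\gamma\varepsilon,\qquad g=\frac{\gamma\ell}{\sqrt\varepsilon}.$$
The first measures the energy lost in one loop, and the second the damping during one passage over the top. Their ratio $g/\Delta=\ell\sqrt\varepsilon$ tends to zero. For $m=1$ we have $g=\gamma/\omega$.

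### 2.2 The loops

The function (1.4), extended by $\Upsilon(\infty)=1$, is continuous and increasing on $(0,\infty]$. We have
$$\int_0^\infty\frac{dy}{y^2+1/4}=\pi,\qquad \int_0^\infty\frac{\log(y^2+1/4)}{y^2+1/4}\,dy=0,$$
so monotone convergence shows that $\Upsilon(t)/t$ increases to $1$ as $t\downarrow0$. Set
$$\Theta(\Delta)=\frac{\Upsilon(\Delta I_a)\,\Upsilon(\Delta I_b)}{\Upsilon(\Delta I_a+\Delta I_b)},\qquad I_{ab}=\Big(\frac1{I_a}+\frac1{I_b}\Big)^{-1}.$$
Then $\Theta(\infty)=1$, and $\Theta(\Delta)/\Delta\to I_{ab}$ as $\Delta\to0$. For the escape problem, $\Theta(\Delta)=\Upsilon(\Delta I_a)$.

### 2.3 The top of the barrier

The second function comes from a model problem at unit temperature, with $H_0=\frac12p^2-\frac1{2m}q^{2m}$.

**Proposition 2.1.** *For each $g>0$ there is exactly one bounded smooth solution $u$ of*
$$p\,\partial_qu+q^{2m-1}\partial_pu+g\,(\partial_p^2u-p\,\partial_pu)=0 \tag{2.1}$$
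*such that*
$$\Psi_m(g):=g\int_{\mathbb R^2}(\partial_pu)^2e^{-H_0}\,dq\,dp<\infty$$
*and such that $(2\pi)^{-1/2}\int p^2u\,e^{-p^2/2}dp$ tends to $1$ as $q\to-\infty$ and to $0$ as $q\to+\infty$. The function $\Psi_m$ is positive and continuous, and*
$$\lim_{g\to0}\Psi_m(g)=1,\qquad \lim_{g\to\infty}g\,\Psi_m(g)=c_m:=\frac{\sqrt{2\pi}}{\int_{\mathbb R}e^{-q^{2m}/2m}\,dq}.$$
*Moreover $\Psi_1(g)=\sqrt{1+g^2/4}-g/2$.*

We know no closed form for $\Psi_m$ when $m\ge2$.

## 3 First-passage times for arbitrary friction

### 3.1 Capacities

The generator of (1.1) is $\mathcal L=X+\gamma S$, where
$$X=p\,\partial_q-V'\partial_p,\qquad S=\varepsilon\,\partial_p^2-p\,\partial_p.$$
The measure $d\mu=e^{-H/\varepsilon}dq\,dp$ is invariant. With respect to it, $X$ is antisymmetric and $S$ is symmetric. The left well has mass
$$Z_a=\mu(q<0)=\frac{2\pi\varepsilon}{\omega_a}\,e^{-V(a)/\varepsilon}\,[1+o(1)].$$

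Let $\hat\tau$ be the entrance time of $\widehat B$. For $r>0$, the role of the equilibrium potential is played by
$$v(x)=v_r(x)=1-\mathbb E^x e^{-r\hat\tau}.$$
For suitable $r$, this function is close to $v_a:=v(a,0)$ in the left well and to $v_b:=0$ in the right well. We define its flux, and the capacity, by
$$J(q)=-\int p\,v(q,p)\,e^{-H/\varepsilon}dp,\qquad \operatorname{cap}=\frac{J(0)}{v_a}.$$
The relevant order of magnitude of $r$ is
$$r_0=\frac{\varepsilon\kappa_0}{Z_a},\qquad\text{where }\kappa_0=\min\{\Delta,\,1,\,1/g\}.$$

**Theorem 3.1.** *Fix $\theta>0$ and let $r=\theta r_0$. As $\varepsilon\to0$, uniformly in $\gamma>0$,*
$$\operatorname{cap}=\varepsilon\,\Theta(\Delta)\,\Psi_m(g)\,[1+o(1)].$$

### 3.2 Transition and escape times

Our main result is the following.

**Theorem 3.2.** *Let*
$$k=\frac{\omega_a}{2\pi}\,\Theta\Big(\frac\gamma\varepsilon\Big)\,\Psi_m\Big(\frac{\gamma\ell}{\sqrt\varepsilon}\Big)\,e^{-[V(0)-V(a)]/\varepsilon}.$$
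*Then*
$$\lim_{\varepsilon\to0}\ \sup_{\gamma>0}\ \sup_{x\in A}\ \big|k\,\mathbb E^x\tau-1\big|=0.$$
*With the same uniformity, $k\tau$ converges in law to an exponential variable of mean one.*

For $m=1$ this is the formula of Mel'nikov and Meshkov, in both its single-well and its double-well form.

## 4 Crossovers

Let $\gamma=\gamma(\varepsilon)$ be arbitrary, and write $\kappa=\Theta(\Delta)\Psi_m(g)$. Section 2 gives the following list.

**Corollary 4.1.** *As $\varepsilon\to0$:*

1. *if $\gamma\ll\varepsilon$, then $\kappa\sim\gamma I_{ab}/\varepsilon$;*
2. *if $\gamma\asymp\varepsilon$, then $\kappa\sim\Theta(\gamma/\varepsilon)$;*
3. *if $\varepsilon\ll\gamma\ll\varepsilon^{(m-1)/2m}$, then $\kappa\to1$;*
4. *if $\gamma\asymp\varepsilon^{(m-1)/2m}$, then $\kappa\sim\Psi_m(g)$;*
5. *if $\gamma\gg\varepsilon^{(m-1)/2m}$, then*
$$\kappa\sim\frac1\gamma\,\frac{\int_{\mathbb R}e^{-p^2/2\varepsilon}\,dp}{\int_a^b e^{V(q)/\varepsilon}\,dq}.$$

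Both extreme cases have the form found in [BG10]. In case 5, the transversal variable is the momentum and the longitudinal one is the position. Dividing time by $\gamma$ recovers the one-dimensional overdamped law for flat saddles. In case 1, the longitudinal variable is the energy and the transversal integral is the action. The two wells then act as resistors in series.

**Remark 4.2.** For the escape over a quadratic barrier, Theorem 3.2 gives the exact range of each of Kramers' formulas. Formula (1.2) holds if and only if $\gamma/\varepsilon\to\infty$, and (1.3) holds if and only if $\gamma/\varepsilon\to0$.

**Example 4.3.** For $V(q)=\frac14q^4-\frac12q^2$ we have $I_a=I_b=\frac43$. Uniformly in $\gamma$, the mean transition time is
$$\mathbb E^x\tau=\sqrt2\,\pi\,\frac{\Upsilon(8\gamma/3\varepsilon)}{\Upsilon(4\gamma/3\varepsilon)^2}\,\Big(\sqrt{1+\gamma^2/4}+\frac\gamma2\Big)\,e^{1/4\varepsilon}\,[1+o(1)].$$

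## 5 Proofs

To prove uniformity it suffices to consider arbitrary sequences $\varepsilon_n\to0$, $\gamma_n>0$ and $x_n\in A$. We omit the index and pass to subsequences when convenient. Constants $C,c>0$ are independent of $\varepsilon$ and $\gamma$. *Exponentially small* means at most $e^{-c/\varepsilon}$ for small $\varepsilon$.

Fix $q_*>0$ so small that $[-q_*,q_*]\subset(a,b)$, that $V>-h$ on this interval, and that $\{q\le q_*\}$ does not meet the closure of $\widehat B$. Since $\ell\ge c\sqrt\varepsilon$,
$$\frac{\kappa_0}{\gamma}\le\frac{C}{\varepsilon(1+\gamma)^2},\qquad r_0\le\frac{C\gamma}{(1+\gamma)^2Z_a}. \tag{5.1}$$
Note that both $1/Z_a$ and $\mu(H\ge-h)/Z_a$ are exponentially small.

### 5.1 Estimates along fibres

**Lemma 5.1.** *Outside the closure of $\widehat B$, the function $v$ is smooth and solves $\mathcal Lv=-r(1-v)$. Integrating over that region,*
$$\gamma\varepsilon\int(\partial_pv)^2\,d\mu\le2rZ_a. \tag{5.2}$$

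*Proof.* Let $\varphi\ge0$ be smooth, bounded, and positive exactly on $\widehat B$. Set
$$v^{(n)}(x)=r\,\mathbb E^x\int_0^\infty\exp\Big\{-rt-n\int_0^t\varphi(x_s)\,ds\Big\}\,dt.$$
Then $0\le v^{(n)}\le1$ and $v^{(n)}\downarrow v$. By the Feynman–Kac formula and Hörmander's theorem [Hö67], $v^{(n)}$ is a smooth solution of $(r+n\varphi-\mathcal L)v^{(n)}=r$. Hypoelliptic interior estimates give local smooth convergence where $\varphi$ vanishes. Furthermore,
$$\tfrac12\mathcal L\big((v^{(n)})^2\big)\ge\gamma\varepsilon(\partial_pv^{(n)})^2-rv^{(n)}.$$
Integrate this against a cutoff that depends only on $H$, and is therefore annihilated by $X$. Removing the cutoff gives $\gamma\varepsilon\int(\partial_pv^{(n)})^2d\mu\le r\int v^{(n)}d\mu$. Now let $n\to\infty$ and use $\int v\,d\mu\le\mu(\widehat B^c)\le2Z_a$. ∎

Since $v$ is bounded, its equation can be tested against functions with Gaussian decay in $p$. In particular, let $\chi=\chi(H/\varepsilon)$, where $\chi'$ has compact support. Since $X\chi=0$,
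$$\Big[\int p\,\chi v\,e^{-H/\varepsilon}dp\Big]_{q'}^{q''}=\int_{q'<q<q''}\big(\chi\,\mathcal Lv-\gamma\,v\,S\chi\big)\,d\mu, \tag{5.3}$$
provided that the support of $\chi$ in this strip avoids the closure of $\widehat B$. If $\chi$ vanishes near $p=0$ in the strip, then (5.3) holds separately for $p>0$ and for $p<0$. Taking $\chi=1$ gives
$$J(q)=r\int_{q'<q}(1-v)\,d\mu\qquad\text{for } q\le q_*. \tag{5.4}$$

Write $\langle\cdot\rangle$ for the average over $p$ under the centred Gaussian law of variance $\varepsilon$. Define the weighted mean and the energy of $v$ on a fibre by
$$M(q)=\frac{\langle p^2v\rangle}{\varepsilon},\qquad D(q)=\int(\partial_pv)^2e^{-H/\varepsilon}dp.$$
Integrals of $D$ will be taken over fibres to the left of $\widehat B$, so that (5.2) bounds them by $2rZ_a/\gamma\varepsilon$.

**Lemma 5.2.** *Let $r\le\gamma$. On fibres to the left of $\widehat B$,*
$$|v(q,p)-M(q)|^2\le\frac{C\varepsilon}{|p|+\sqrt\varepsilon}\,D(q)\,e^{H(q,p)/\varepsilon}, \tag{5.5}$$
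$$M'(q)=\frac{V'(q)}{\varepsilon}\langle p\,\partial_pv\rangle-\frac{\gamma+r}{\varepsilon\sqrt{2\pi\varepsilon}}\,e^{V(q)/\varepsilon}J(q), \tag{5.6}$$
$$|M(q'')-M(q')|^2\le\frac C{\sqrt\varepsilon}\int_{q'}^{q''}\Big(\frac{V'^2}\varepsilon+\gamma^2\Big)e^{V/\varepsilon}dq\ \int D\,dq. \tag{5.7}$$

*Proof.* The Cauchy–Schwarz inequality along the fibre gives
$$|v(q,p)-v(q,0)|^2\le D(q)\int_0^{|p|}e^{H(q,y)/\varepsilon}dy\le D(q)\,e^{H(q,p)/\varepsilon}\min\{|p|,2\varepsilon/|p|\}.$$
Averaging the square root with weight $p^2/\varepsilon$ yields $|M(q)-v(q,0)|^2\le C\sqrt\varepsilon\,D(q)e^{V(q)/\varepsilon}$. The two bounds imply (5.5).

Next, multiply the equation for $v$ by $p$ and average. This gives
$$\varepsilon M'=V'\langle p\,\partial_pv\rangle+(\gamma+r)\langle pv\rangle,$$
which is (5.6). We have $\langle pv\rangle=\varepsilon\langle\partial_pv\rangle$ and $\langle(\partial_pv)^2\rangle=De^{V/\varepsilon}/\sqrt{2\pi\varepsilon}$. Hence the Cauchy–Schwarz inequality, first in $p$ and then in $q$, gives (5.7). ∎

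### 5.2 A priori bounds

Let $\mathcal U$ be the union of small closed balls $\mathcal U_a$, $\mathcal U_0$ and $\mathcal U_b$ around the three equilibria, with $\mathcal U_b\subset B$.

**Lemma 5.3.** *Fix $\eta\in(0,h]$ and take the balls small enough. There are a number $\delta\asymp\gamma(1+\gamma)^{-2}$ and a function $Y$ with $c\le Y\le Ce^{2H}$ such that*
$$\mathcal LY\le-c\delta Y+C\delta\,1_{\mathcal U}. \tag{5.8}$$
*Let $T$ be the hitting time of $\mathcal U\cup\{q=0\}$. Uniformly for $x\in\{q>0,\ H\le-\eta\}$, we have $\mathbb E^xT\le C/\delta$, and $\mathbb P^x(x_T\notin\mathcal U_b)$ is exponentially small.*

*Proof.* Choose a smooth $\tilde V$ equal to $V$ on a neighbourhood of $\{V\le0\}$, with $\tilde V'$ and $\tilde V''$ bounded. Outside that neighbourhood we require that $\tilde V'$ have the sign of $V'$ and that $c\le|\tilde V'|\le|V'|$. For a constant $N\ge2\|\tilde V''\|_\infty$, put
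$$\delta=\frac{\gamma}{N+\gamma^2},\qquad\alpha=\frac N{N+\gamma^2},\qquad G=\alpha H+(1-\alpha)\tilde V+\delta p\tilde V'.$$
Then
$$\tilde V-\frac{\|\tilde V'\|_\infty^2}{2N}\le G\le H+\frac{|p|\,\|\tilde V'\|_\infty}{2\sqrt N}.$$
Using $1-\alpha=\gamma\delta$ and $\alpha\gamma=N\delta$, we compute
$$\mathcal LG=\delta\big(N\varepsilon-Np^2+\tilde V''p^2-\tilde V'V'\big),\qquad\gamma(\partial_pG)^2\le2\delta\,(Np^2+\tilde V'^2).$$
For $0<s\le1/(8\varepsilon)$ it follows that
$$\mathcal Le^{sG}\le s\delta\,e^{sG}\Big(N\varepsilon-\frac N4p^2-\frac34\tilde V'^2\Big).$$
The bracket is at most $-c$ outside $\mathcal U$. Thus $Y=e^G$ satisfies (5.8), which also gives the bound on $\mathbb E^xT$.

Take $N$ large and $\mathcal U_0$ small. Then $G\le-\eta/2$ on $\{H\le-\eta\}$, while $G\ge-\eta/4$ on $\mathcal U_0\cup\{q=0\}$. Since $e^{G/8\varepsilon}$ is a supermartingale up to time $T$, we obtain $\mathbb P^x(x_T\notin\mathcal U_b)\le e^{-\eta/32\varepsilon}$. ∎

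By (5.1), $r_0/\delta$ is exponentially small. We have $v(x)\le r\,\mathbb E^xT+\mathbb P^x(x_T\notin\mathcal U_b)$. Hence, for $r\le\theta r_0$,
$$v\text{ is exponentially small on }\{q>0,\ H\le-\eta\},\text{ and so is }M(q_*). \tag{5.9}$$

The next lemma turns the energy bound into a pointwise one. It takes the place of a Harnack inequality, whose constants would have to be controlled for all $\gamma$.

**Lemma 5.4.** *Let $K\subset(-\infty,q_*]$ be a compact interval containing $a$, and let $h_2>h_1\ge\max_KV$. There is $c>0$ such that, for small $\varepsilon$ and all $r\le r_0e^{-h_2/\varepsilon}$,*
$$|v(q,p)-M(q')|\le e^{-c/\varepsilon}\qquad\text{whenever } q,q'\in K\text{ and }H(q,p)\le h_1.$$

*Proof.* Put $\beta=(h_2-h_1)/5$. Enlarge $K$ slightly to an interval $K'$, still to the left of $\widehat B$, on which $V\le h_1+\beta$. Since $h_2>V(a)$, the ratio $r/\gamma$ is exponentially small. By (5.1) and (5.2),
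$$\int D\,dq\le C\varepsilon^{-1}(1+\gamma)^{-2}e^{-h_2/\varepsilon}.$$
By (5.7), the oscillation of $M$ on $K'$ is exponentially small.

Call a fibre *good* if $D(q)\le e^{-(h_1+2\beta)/\varepsilon}$. By (5.5), $v-M$ is exponentially small on the part of a good fibre where $H\le h_1+\beta$. The remaining fibres have Lebesgue measure less than
$$\rho=(1+\gamma)^{-2}e^{-2\beta/\varepsilon}.$$

Start at $x_0=(q_0,p_0)$, with $q_0\in K$ and $H(x_0)\le h_1$. Choose a good fibre on each side of $q_0$, within distance $\rho$. Let $T'$ be the first time at which the process meets one of these fibres, or $H$ reaches $h_1+\beta$, or $t=1/\gamma$. Up to this time, $p_t$ is bounded. The identity
$$\mathcal L\Big((q-q_0)p+\frac\gamma2(q-q_0)^2\Big)=p^2-(q-q_0)V'$$
therefore gives
$$\gamma\,\mathbb E\int_0^{T'}p_t^2\,dt\le C(1+\gamma)\rho\le Ce^{-2\beta/\varepsilon}.$$
On the other hand,
$$H(x_t)=H(x_0)+\gamma\varepsilon t-\gamma\int_0^tp_s^2\,ds+\sqrt{2\gamma\varepsilon}\int_0^tp_s\,dW_s.$$
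By Markov's and Doob's inequalities, outside an event of exponentially small probability,
$$\gamma\int_0^{T'}p_t^2\,dt\le e^{-\beta/\varepsilon},\qquad\sup_{t\le T'}|H(x_t)-H(x_0)-\gamma\varepsilon t|\le2e^{-\beta/2\varepsilon}.$$
When these bounds hold, $H$ stays below $h_1+\beta$. Moreover, $T'=1/\gamma$ is impossible. Indeed, $V(q_t)$ changes by only $O(\rho)$, so we would have $p_t^2\ge\varepsilon/2$ for $1/(2\gamma)\le t\le1/\gamma$, contradicting the first bound. Thus $x_{T'}$ lies on a good fibre.

Dynkin's formula gives $|v(x_0)-\mathbb Ev(x_{T'})|\le r/\gamma$, which completes the proof. ∎

From here until Section 5.5 we take $r=\theta r_0$. Lemma 5.4, with $h_1=-\eta$ and $h_2=-\eta/2$, shows for every small $\eta>0$ that
$$v-v_a\text{ is exponentially small on }\{q<0,\ H\le-\eta\},\text{ and so is }M(-q_*)-v_a. \tag{5.10}$$
Then (5.4) gives, uniformly for $|q|\le q_*$,
$$J(q)=\theta\varepsilon\kappa_0\,[1-v_a+o(1)]. \tag{5.11}$$

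On $[-q_*,q_*]$ we have $V\le-cq^{2m}$ and $|V'|\le C|q|^{2m-1}$. So the first integral in (5.7), taken between $q$ and the nearer of $\pm q_*$, is at most $C\varepsilon\ell^{-1}(1+g^2)e^{V(q)/2\varepsilon}$. Also $\int D\le C\kappa_0/\gamma$. With $i=a$ for $q<0$ and $i=b$ for $q>0$, we conclude that
$$|M(q)-v_i|\le C\Big(\frac{(1+g^2)\kappa_0}{g}\Big)^{1/2}e^{V(q)/4\varepsilon}+o(1),\qquad|q|\le q_*. \tag{5.12}$$

Pass to a subsequence along which $v_a$, $J(0)/\varepsilon\kappa_0$, $\Delta$, $g$ and $\kappa_0$ converge. Denote the limits by $\bar v$, $\bar j$, $\bar\Delta$, $\bar g$ and $\bar\kappa$, where $\bar\Delta$ and $\bar g$ may be infinite. By (5.11),
$$\bar j=\theta(1-\bar v). \tag{5.13}$$
The next two subsections supply a second relation between $\bar j$ and $\bar v$.

**Proposition 5.5.** *We have $\bar j=\hat\kappa\,\bar v$, where*
$$\hat\kappa=\begin{cases}c_m&\text{if }\bar g=\infty,\\ \Psi_m(\bar g)/\bar\kappa&\text{if }0<\bar g<\infty,\\ \Theta(\bar\Delta)/\bar\kappa&\text{if }\bar g=0\text{ and }\bar\Delta>0,\\ I_{ab}&\text{if }\bar\Delta=0.\end{cases}$$

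### 5.3 Strong and moderate friction

*Proof of Proposition 5.5 for $\bar g=\infty$.* Here $\kappa_0=1/g$. Integrate (5.6) over $[-q_*,q_*]$. The left-hand side tends to $-\bar v$. By the Cauchy–Schwarz argument used for (5.12), the first term on the right contributes $O((\kappa_0/g)^{1/2})=o(1)$. By (5.11), the second contributes
$$-\frac{\bar j+o(1)}{\sqrt{2\pi}\,\ell}\int_{-q_*}^{q_*}e^{V/\varepsilon}dq\ \longrightarrow\ -\frac{\bar j}{c_m}.\qquad∎$$

*Proof of Proposition 5.5 for $0<\bar g<\infty$.* We first examine the model equation (2.1). Let $w$ be a bounded solution of finite energy, and define $M$, $D$ and $J$ from $w$ as above, with $\varepsilon=1$ and $H=H_0$. Suppose that $M$ has limits at $\pm\infty$. The flux $J$ is constant, and the equation for $w^2/2$ gives
$$g\int_{q'}^{q''}D\,dq=\Big[\frac12\int p\,(w-M)^2e^{-H_0}dp-MJ\Big]_{q'}^{q''}.$$
The integral in the bracket equals $2\int(w-M)\,\partial_pw\,e^{-H_0}dp$. It is $O(D(q))$, by the Gaussian Poincaré inequality and the identity $M-\langle w\rangle=\langle p\,\partial_pw\rangle$. Let the endpoints tend to infinity along sequences on which $D\to0$. We obtain
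$$g\int_{\mathbb R}D\,dq=J\,[M(-\infty)-M(+\infty)]. \tag{5.14}$$
If the two limits agree, then $\partial_pw=0$, and (2.1) forces $w$ to be constant. This proves the uniqueness statement in Proposition 2.1. It also shows that $u$, if it exists, has flux $\Psi_m(g)>0$.

Now consider $v(\ell q,\sqrt\varepsilon p)$, and let $w$ be a weak-$*$ limit in $L^\infty$. Then $w$ solves (2.1) with parameter $\bar g$, and it is smooth by hypoellipticity. It has finite energy by (5.2). By (5.12), its weighted mean tends to $\bar v$ at $-\infty$ and to $0$ at $+\infty$. By (5.11), its flux is $\bar\kappa\bar j$.

If $\bar v=0$, then $w=0$ and hence $\bar j=0$, contradicting (5.13). Therefore $u=w/\bar v$ solves the model problem, and $\bar\kappa\bar j=\Psi_m(\bar g)\bar v$. As $\bar g$ can be prescribed, this also proves the existence statement in Proposition 2.1. ∎

### 5.4 Weak friction

Assume now that $\bar g=0$. Then $\kappa_0=\min\{\Delta,1\}$ and $g/\kappa_0\to0$.

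Parametrise each loop $i\in\{a,b\}$ of the separatrix from the origin, in the direction of the Hamiltonian flow, by
$$d\sigma=\frac{\Delta}{\kappa_0}\sqrt{-2V(q)}\,|dq|.$$
The length of the loop tends to $\Sigma_i=\max\{1,\bar\Delta\}\,I_i$. For the escape problem, we use only the initial arc $0<q\le q_*$ of loop $b$.

Let $v(\sigma,z)$ be the value of $v$ at the point of energy $\varepsilon z$ that has the same position and the same sign of momentum as the point $\sigma$. Set $v(\sigma,z)=0$ if there is no such point. For $\chi\in C_c^\infty(\mathbb R)$, let
$$F_\chi(\sigma)=\int v(\sigma,z)\,\chi(z)\,e^{-z}dz.$$
Near the start of a loop, $\sigma\asymp(g/\kappa_0)(|q|/\ell)^{m+1}$. Hence $V(q)/\varepsilon\to-\infty$ for every fixed $\sigma\in(0,\Sigma_i)$ other than the turning point $\Sigma_i/2$. If $|q|\le q_*$ at such a point, then
$$|V(q)|/\varepsilon\ge c\,(\sigma\kappa_0/g)^{2m/(m+1)},$$
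and (5.12) gives $M(q)-v_i\to0$.

Let $P_t\psi(z)=\mathbb E\,\psi(z-t+\sqrt{2t}\,\mathcal N)$, where $\mathcal N$ is a standard normal variable. This is the semigroup generated by $\partial_z^2-\partial_z$.

**Lemma 5.6.** *Along a subsequence there are bounded functions $\phi_a,\phi_b$ on $\mathbb R$ with the following properties.*

1. *$|\phi_a(z)-\bar v|+|\phi_b(z)|\le Ce^{z/2}$, and*
$$\frac{J(0)}\varepsilon\longrightarrow\int_0^\infty(\phi_a-\phi_b)\,e^{-z}dz.$$
2. *If $\bar\Delta=\infty$, then $\phi_a=\bar v$ and $\phi_b=0$. For the escape problem, $\phi_b=0$ in all cases.*
3. *If $\bar\Delta<\infty$ and $I_i<\infty$, then $\phi_i=P_{\bar\Delta I_i}\psi_i$. Here $(\psi_a,\psi_b)$ equals $(\phi_a,\phi_b)$ on $z<0$ and $(\phi_b,\phi_a)$ on $z>0$.*

*Proof. Step 1: the limit equation.* Let $\chi'$ be compactly supported. We have
$$S\chi=\frac{p^2}\varepsilon(\chi''-\chi')+\chi',\qquad d\mu=\varepsilon e^{-z}\,\frac{dz\,dq}{|p|}.$$
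Consider an arc of bounded $\sigma$-length, and the part $\Omega$ of phase space lying over it. If the arc contains the outer turning point, we include the points beyond it. We claim that
$$\frac\gamma\varepsilon\int_\Omega v\,S\chi\,d\mu=\kappa_0\Big[\int_{\rm arc}F_{\chi''-\chi'}\,d\sigma+o(1)\Big]. \tag{5.15}$$

Fix a large $R$. Where $V\le-R\varepsilon$, on the support of $S\chi$ we have $|p|=\sqrt{-2V}\,[1+O(1/R)]$ and $\varepsilon/p^2=O(1/R)$. This region gives the main term, with an error $O(\kappa_0/R)$. The rest of the support has area $O_R(\ell\sqrt\varepsilon)$, and the integrand is $O_R(1)$ there. It contributes $O_R(g)=o(\kappa_0)$, and the corresponding part of the arc has length $O_R(g/\kappa_0)=o(1)$. Letting $R\to\infty$ proves (5.15).

For $\chi\in C_c^\infty$, the term containing $\mathcal Lv$ in (5.3) is $O(r)=o(\varepsilon\kappa_0)$. So (5.3) and (5.15) give
$$F_\chi(\sigma'')-F_\chi(\sigma')=-\kappa_0\int_{\sigma'}^{\sigma''}F_{\chi''-\chi'}\,d\sigma+o(\kappa_0).$$
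To cross the turning point, take one end of the strip in (5.3) beyond the support of $\chi$.

We now apply the Arzelà–Ascoli argument to a countable dense family of functions $\chi$. Along a subsequence, $v(\sigma,\cdot)$ converges weak-$*$, for each fixed $\sigma$ as above, to a function $U_i(\sigma,\cdot)$ with values in $[0,1]$. The limit is weak-$*$ continuous up to the finite endpoints, and it solves
$$\partial_\sigma U_i+\bar\kappa\,(\partial_z^2-\partial_z)U_i=0$$
weakly. Bounded solutions of the heat equation are unique, so
$$U_i(\sigma')=P_{\bar\kappa(\sigma''-\sigma')}U_i(\sigma'')\qquad\text{for }\sigma'<\sigma''. \tag{5.16}$$
Define $\phi_i=U_i(0)$, and $\psi_i=U_i(\Sigma_i)$ when $\Sigma_i<\infty$.

*Step 2: the top of the barrier.* Apply (5.3) and (5.15) between $q=0$ and a point close to either end of a loop, and then let the arc shrink.

If $\chi$ is supported in $z>0$, the two signs of $p$ can be treated separately. We find that $v(0,\sqrt{2\varepsilon z})$ converges weak-$*$ to $\phi_b$, and also to $\psi_a$ when the latter is defined. Likewise $v(0,-\sqrt{2\varepsilon z})$ converges to $\phi_a$ and to $\psi_b$. This gives the limit of $J(0)/\varepsilon$.

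If $\chi$ is supported in $z<0$, there is no boundary term at $q=0$, and we find $\psi_i=\phi_i$ on $z<0$. Since $\bar\kappa\Sigma_i=\bar\Delta I_i$, property 3 follows from (5.16).

*Step 3: decay.* Let $\sigma_*\in(0,\infty]$ be the limiting length of the initial arc $|q|\le q_*$. On this arc put $d(\sigma)^2=\varepsilon D(q)/\sqrt{-2V(q)}$. Then
$$\int d(\sigma)^2\,d\sigma\le\frac\gamma{\kappa_0}\int D\,dq\le C.$$
Write $\bar v_a=\bar v$ and $\bar v_b=0$, and let
$$N_i(\sigma)=\big\|e^{-z/2}\,(U_i(\sigma,z)-\bar v_i)\big\|_\infty.$$
By (5.5) and the convergence $M(q)\to\bar v_i$, we have $N_i(\sigma)\le C\liminf d(\sigma)$. Fatou's lemma gives $\int_0^{\sigma_*}N_i^2\,d\sigma\le C$.

Since $P_te^{z/2}=e^{-t/4}e^{z/2}$, (5.16) implies $N_i(0)\le N_i(\sigma)$. Therefore $N_i(0)^2\le C/\sigma_*$. This completes the proof of property 1. It also proves property 2 when $\bar\Delta=\infty$, because then $\sigma_*=\infty$.

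Finally, consider the escape problem with $\bar\Delta<\infty$. The Hamiltonian orbit through a fixed point of the initial arc of loop $b$ enters $B$ in finite time. As $\gamma\to0$, the process converges to the Hamiltonian flow on bounded time intervals, and $r\to0$. Hence $v(\sigma,z)\to0$ on this arc, and $\phi_b=0$. ∎

*Proof of Proposition 5.5 for $\bar g=0$.* If $\bar\Delta=\infty$, Lemma 5.6 gives $J(0)/\varepsilon\to\bar v$, as required. If $0<\bar\Delta<\infty$, Lemma 5.6 and Lemma A.1 give $J(0)/\varepsilon\to\Theta(\bar\Delta)\,\bar v$.

Suppose that $\bar\Delta=0$. Then $\bar\kappa=0$, so $U_i(\sigma)=\phi_i$ for all $\sigma$. By property 3, $\phi_a=\phi_b$ on $z>0$. On compact sets of $(\sigma,z)$ inside the initial arcs,
$$\gamma\varepsilon(\partial_pv)^2\,d\mu=\varepsilon\kappa_0\,[1+o(1)]\,(\partial_zv)^2e^{-z}\,dz\,d\sigma.$$
Thus (5.2) shows that $\phi_i\in H^1_{\rm loc}(\mathbb R)$. In particular, both functions are continuous and $\phi_a(0)=\phi_b(0)$.

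Take $\chi$ with $\chi'\in C_c^\infty((-\infty,0))$, $\chi(-\infty)=0$ and $\chi(0)=1$. Apply (5.3) on $\{q<0\}$, and for the transition problem also on $\{q>0\}$. The boundary terms are $-J(0)$ and $J(0)$, and the terms containing $\mathcal Lv$ are again $o(\varepsilon\kappa_0)$. By (5.15) and an integration by parts,
$$\bar j=-I_a\int\phi_a'\,\chi'\,e^{-z}dz=I_b\int\phi_b'\,\chi'\,e^{-z}dz.$$
As $\chi$ is arbitrary, $\phi_a'=-\bar j\,e^z/I_a$ and $\phi_b'=\bar j\,e^z/I_b$ on $z<0$. For the escape problem, the last formula holds because $\phi_b=0$. Integrating from $-\infty$ and equating the values at $0$ gives
$$\bar v-\frac{\bar j}{I_a}=\frac{\bar j}{I_b},$$
that is, $\bar j=I_{ab}\bar v$. ∎

Combining Proposition 5.5 with (5.13), we obtain in all cases
$$v_a\longrightarrow\frac\theta{\theta+\hat\kappa},\qquad\frac{\operatorname{cap}}{\varepsilon\kappa_0}\longrightarrow\hat\kappa. \tag{5.17}$$

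*Proof of Proposition 2.1.* Existence, uniqueness and positivity were shown in Section 5.3. Let $g_n\to\bar g\in[0,\infty]$. By (5.17) for constant $g=g_n$, we can choose $\varepsilon_n\le1/n$ so small that $\Delta\ge n$ and
$$\Big|\frac{\operatorname{cap}}{\varepsilon_n\Psi_m(g_n)}-1\Big|\le\frac1n.$$
Applying (5.17) to this diagonal sequence gives $\Psi_m(g_n)/\kappa_0\to\hat\kappa$. This proves continuity and both limits.

For $m=1$, let $\lambda>0$ solve $\lambda^2+g\lambda=1$, and let $\Phi$ be the standard normal distribution function. Kramers' function
$$u=\Phi\big(-\sqrt{\lambda/g}\,(p+q/\lambda)\big)$$
solves (2.1) and has the required limits. Its energy is a Gaussian integral, which converges because $\lambda^2+g\lambda/2<1$. Its flux at $q=0$ is $(1+g/\lambda)^{-1/2}=\lambda$. By (5.14), $\Psi_1(g)=\lambda$. ∎

*Proof of Theorem 3.1.* By Sections 2.2 and 2.3, $\Theta(\Delta)\Psi_m(g)/\kappa_0\to\hat\kappa$ in each of the four cases. The theorem now follows from (5.17). ∎

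### 5.5 First-passage times

The last proof also shows that $k/r_0\to\hat\kappa$. To pass from Laplace transforms to means, we need a rough bound that holds for all starting points.

**Lemma 5.7.** *For every $\eta>0$ and small $\varepsilon$, with $t_1=3e^{2\eta/\varepsilon}/r_0$,*
$$\mathbb E^x\tau^2\le Ce^{2H(x)}\,t_1^2\qquad\text{for all }x\in\mathbb R^2.$$

*Proof.* Take the balls in Lemma 5.3 so small that $H\le\eta$ and $q\le q_*$ on $\mathcal U_a\cup\mathcal U_0$. Apply Lemma 5.4 with $h_1=\eta$, $h_2=2\eta$ and $r=3/t_1$, to an interval $K$ ending at $q_*$. Together with (5.9), it shows that $v_r=o(1)$ on $\mathcal U_a\cup\mathcal U_0$. So from these balls, $\widehat B$ is reached within time $t_1/3$ with probability $1-o(1)$.

By Lemma 5.3, $B$ is then reached within a further time $t_1/3$ with probability $1-o(1)$. By (5.8), the mean hitting time of $\mathcal U$ is at most $CY(x)/\delta$. Since $\delta t_1\to\infty$ and $Y\ge c$, we obtain, uniformly in $x$,
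$$\mathbb P^x(\tau>t_1)\le o(1)\,Y(x),\qquad\mathbb E^xY(x_{t_1})\le o(1)\,Y(x)+C_1.$$
The second bound also comes from (5.8). It follows that
$$\mathbb E^x\big[Y(x_{t_1})+2C_1;\ \tau>t_1\big]\le\tfrac12\big(Y(x)+2C_1\big).$$
Iterating gives $\mathbb P^x(\tau>jt_1)\le C\,Y(x)\,2^{-j}$ for all integers $j\ge0$. ∎

*Proof of Theorem 3.2.* We first compare $\tau$ with $\hat\tau\le\tau$. They coincide for the escape problem. For the transition problem, Lemma 5.3 and the Cauchy–Schwarz inequality give, for $y$ in the closure of $\widehat B$,
$$\mathbb E^y\tau\le C/\delta+e^{-c/\varepsilon}\,(\mathbb E^y\tau^2)^{1/2}.$$
This is $o(1/r_0)$, by Lemma 5.7 with $\eta$ small. It therefore suffices to treat $\hat\tau$.

By (5.10) and (5.17), for every $\theta>0$ and uniformly on $A$,
$$\mathbb E^xe^{-\theta r_0\hat\tau}\longrightarrow\frac{\hat\kappa}{\hat\kappa+\theta}.$$
Thus $r_0\hat\tau$ converges in law to an exponential variable of rate $\hat\kappa$. This proves the statement about the law.

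Next we show that $w(x)=\mathbb E^x\hat\tau$ is nearly constant on $A$. Take $r=r_0e^{-5\eta/\varepsilon}$. On $A$, Lemma 5.7 gives
$$0\le w-\frac{v_r}r\le\frac r2\,\mathbb E^x\hat\tau^2\le\frac{Ce^{-\eta/\varepsilon}}{r_0}.$$
By Lemma 5.4, the oscillation of $v_r$ on $A$ is at most $2e^{-c/\varepsilon}$, with $c$ independent of $\eta$. Choosing $\eta<c/5$ shows that the oscillation of $w$ on $A$ is $o(1/r_0)$.

Finally, let $\pi$ be $\mu$ conditioned on $A$, and let $t=1/r_0$. The Markov property gives
$$\pi(w)=\mathbb E^\pi(\hat\tau\wedge t)+\mathbb E^\pi\big[w(x_t);\ \hat\tau>t\big].$$
Since $\mu$ is invariant, the law of $x_t$ has density at most $1/\mu(A)$ with respect to $\mu$. Also $\widehat B^c\setminus A\subset\{H\ge-h\}$. Hence the event $\{\hat\tau>t,\ x_t\notin A\}$ has probability $o(1)$. By Lemma 5.7, its contribution to the last term is at most
$$\frac{C\,t_1}{\mu(A)}\int_{H\ge-h}e^{H}\,d\mu,$$
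which is $o(1/r_0)$ for small $\eta$. On $\{x_t\in A\}$ we may replace $w(x_t)$ by $\pi(w)+o(1/r_0)$. Using the convergence in law, we get
$$r_0\,\pi(w)\,\big[1-e^{-\hat\kappa}+o(1)\big]=\frac{1-e^{-\hat\kappa}}{\hat\kappa}+o(1).$$
Therefore $r_0w\to1/\hat\kappa$ uniformly on $A$. Since $k/r_0\to\hat\kappa$, the theorem follows. ∎

## Appendix A. The Wiener–Hopf problem

The calculation below is the one in [MM86]. We arrange it so that it applies to every solution having the properties found in Lemma 5.6.

**Lemma A.1.** *Let $0<\bar\Delta<\infty$, and let $\phi_a,\phi_b$ be as in Lemma 5.6. Then*
$$\int_0^\infty(\phi_a-\phi_b)\,e^{-z}dz=\Theta(\bar\Delta)\,\bar v.$$

*Proof.* Let $f=\phi_a-\phi_b$ and $t_i=\bar\Delta I_i$. Define
$$F_+(\zeta)=\int_0^\infty f\,e^{-\zeta z}dz,\qquad F_-(\zeta)=\int_{-\infty}^0(f-\bar v)\,e^{-\zeta z}dz-\frac{\bar v}\zeta.$$
The function $F_+$ is holomorphic for $\operatorname{Re}\zeta>0$. The function $F_-+\bar v/\zeta$ is holomorphic for $\operatorname{Re}\zeta<\frac12$.

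In the strip $0<\operatorname{Re}\zeta<\frac12$, let $\hat\phi_a$ and $\hat\phi_b$ be the two-sided Laplace transforms of $\phi_a-\bar v$ and of $\phi_b$. Then $\hat\phi_a-\hat\phi_b=F_++F_-$. On such transforms, $1-P_t$ acts as multiplication by
$$\Lambda_t(\zeta)=1-e^{-t\zeta(1-\zeta)}.$$
We set $\Lambda_\infty=1$. Since $\psi_a=\phi_a-f1_{z>0}$ and $\psi_b=\phi_b+f1_{z>0}$, property 3 becomes
$$\Lambda_{t_a}\hat\phi_a=-(1-\Lambda_{t_a})F_+,\qquad\Lambda_{t_b}\hat\phi_b=(1-\Lambda_{t_b})F_+.$$
The second equation also holds for the escape problem, where $\phi_b=0$. Eliminating $\hat\phi_a$ and $\hat\phi_b$ gives
$$Q\,F_-=-F_+,\qquad Q=\frac{\Lambda_{t_a}\Lambda_{t_b}}{\Lambda_{t_a+t_b}}.$$

In the strip $0<\operatorname{Re}\zeta<1$ we have $|1-\Lambda_t|<1$. Thus $\log Q$ is holomorphic there, with Gaussian decay on vertical lines. Cauchy's formula gives $Q=Q_+Q_-$, where
$$\log Q_\pm(\zeta)=\mp\frac1{2\pi i}\int_{s-i\infty}^{s+i\infty}\frac{\log Q(\xi)}{\xi-\zeta}\,d\xi.$$
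Here $s\in(0,1)$ is chosen with $s<\operatorname{Re}\zeta$ for $Q_+$, and with $s>\operatorname{Re}\zeta$ for $Q_-$. The function $\log Q_+$ is holomorphic for $\operatorname{Re}\zeta>0$ and bounded for $\operatorname{Re}\zeta\ge\frac14$. The function $\log Q_-$ is holomorphic for $\operatorname{Re}\zeta<1$ and bounded for $\operatorname{Re}\zeta\le\frac14$.

The two sides of the identity
$$Q_-F_-+\frac{\bar v\,Q_-(0)}\zeta=-\frac{F_+}{Q_+}+\frac{\bar v\,Q_-(0)}\zeta$$
therefore define a bounded entire function. It tends to $0$ as $\zeta\to+\infty$, so it vanishes identically. Hence $F_+(1)=\bar v\,Q_+(1)\,Q_-(0)$. Taking $s=\frac12$ gives
$$\log Q_+(1)+\log Q_-(0)=\frac1{2\pi}\int_{-\infty}^\infty\frac{\log Q(\frac12+iy)}{y^2+1/4}\,dy=\log\Theta(\bar\Delta).\qquad∎$$
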